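\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand{\Coh}{\mathrm{H}}
\newcommand{\Par}{\mathcal{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\dd}{\mathfrak{d}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\baselineskip=15pt

\title[Isomonodromic deformations in large rank]{Isomonodromic deformations and very
stable vector bundles of large rank}
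\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Take a holomorphic connection of rank $r$ on a compact Riemann surface of genus $g$, and deform
it isomonodromically. Landesman and Litt proved that the general underlying vector bundle is
semistable if $r<2\sqrt{g+1}$, and they gave counterexamples of rank at most exponential in $g$.
We prove semistability for all $r\leq\exp(c\,g^{1/25})$. In the same range the general bundle is
very stable if the monodromy is Zariski dense in $\SL(r,\C)$. Both statements come from a Zariski
density theorem for isomonodromic deformations. Its main ingredient is that an irreducible
representation of a surface group, of rank in this range, stays irreducible on a small subsurface.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a compact connected Riemann surface of genus $g\geq 2$, and let $E\longrightarrow X$ be
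a holomorphic vector bundle of rank $r$ with a holomorphic connection $\delta$. The degree of $E$ is
zero, so $E$ is \emph{semistable} exactly when it has no subbundle of positive degree. Following
Laumon, $E$ is called \emph{very stable} if zero is the only nilpotent element of
$\Coh^0(X,\End(E)\otimes K_X)$. Very stable bundles are stable, and they form a nonempty open subset
of the moduli space \cite{La}.

Write $\Sigma$ for the surface underlying $X$, put $\pi=\pi_1(\Sigma,x)$, and let
$\rho:\pi\to\GL(r,\C)$ be the monodromy of $\delta$. For every point $t$ of the Teichm\"uller space
$\Par$, the representation $\rho$ defines a bundle with connection $(E_t,\delta_t)$ on the Riemann
surface $X_t$. This family is the \emph{universal isomonodromic deformation} of $(X,E,\delta)$. We
say that a property holds for \emph{general} $t$ if it holds outside a proper closed analytic
subset of $\Par$. Biswas, Heu and Hurtubise proposed that this family should be transverse to the
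loci of exceptional bundles. The basic instance of their principle is the question:

\emph{Is the vector bundle $E_t$ semistable, or even very stable, for general $t$?}

For irreducible connections of rank two, also with logarithmic poles, the general $E_t$ is stable by
\cite{He} and very stable by \cite{BHH2}. As explained at the end of \cite{BHH2}, the proof of very
stability does not extend to higher rank. Semistability in every rank was asserted in \cite{BHH1},
but Landesman and Litt showed that the answer depends on the size of $r$.

\begin{theorem}[\cite{LL}]\label{thmLL}
If $\delta$ is irreducible and $r<2\sqrt{g+1}$, then $E_t$ is semistable for general $t$. On the
other hand, for every $g\geq2$ there is an irreducible connection for which no $E_t$ is semistable.
\end{theorem}

Ramirez-Cote has refined the first statement to stability when $r<2\sqrt g$ \cite{RC}. The
counterexamples come from the Kodaira--Parshin construction. Counting the covers that it uses shows
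that their rank can be taken to be at most exponential in $g$. Theorem \ref{thmLL} thus leaves open
the range between $\sqrt g$ and an exponential of $g$. We show that the principle holds up to the
exponential of a power of $g$.

\begin{theorem}\label{thm1}
There is an absolute constant $c>0$ such that the following holds whenever
$$r\,\leq\,\exp\big(c\,g^{1/25}\big)\,.$$
\begin{enumerate}
\item For every $(X,E,\delta)$, the bundle $E_t$ is semistable for general $t$.
\item If the Zariski closure of $\rho(\pi)$ contains $\SL(r,\C)$, then $E_t$ is very stable for
general $t$.
\end{enumerate}
\end{theorem}

So the logarithm of the least rank in which semistability can fail lies between constant multiples
of $g^{1/25}$ and of $g$. By the argument of \cite{LL}, part (1) also shows that a local system in
this range which underlies a polarizable variation of Hodge structure on the general $X_t$ is
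unitary.

In fact, we treat all algebraic properties at once. An \emph{algebraic condition} is a set $Z$ of
isomorphism classes of triples $(X,E,\delta)$, of genus $g$ and rank $r$, which cuts out a Zariski
closed subset of the base of every algebraic family of such triples. Failure of semistability is an
algebraic condition, and so is failure of very stability \cite{La}.

\begin{theorem}\label{thm2}
There is an absolute constant $C$ with the following property. Let $G$ be the Zariski closure of
$\rho(\pi)$. Assume that its Lie algebra $\g$ is nonzero, semisimple and irreducible as a
$G$-module, and that $g\geq C(\log\dim G)^{25}$. Let $Y_\rho$ be the irreducible component of
$\Hom(\pi,G)$ through $\rho$.
\begin{enumerate}
\item The Zariski closure of the set of all conjugates of mapping class group translates of $\rho$
contains $Y_\rho$.
\item An algebraic condition which holds for $(X_t,E_t,\delta_t)$ for all $t$ holds for every
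connection, on every $X_t$, whose monodromy lies in $Y_\rho$.
\end{enumerate}
\end{theorem}

The component $Y_\rho$ is unique, because $\Coh^2(\pi,\g)=0$ makes $\rho$ a smooth point. For
$G=\SL(r,\C)$ the theorem says that each isomonodromic deformation with Zariski dense monodromy is
Zariski dense in the moduli space of curves with a flat $G$-bundle.

The proofs in \cite{BHH2} and \cite{LL} study first order deformations of the curve. We work with
the monodromy instead, and the main step is the following topological statement.

\begin{theorem}\label{thm3}
There is an absolute constant $C$ such that, if $\rho:\pi\to\GL(r,\C)$ is irreducible, $r\geq2$ and
$g\geq C(\log r)^{25}$, then $\Sigma$ contains nine disjoint subsurfaces $S$ with the following
property. Each has one boundary component and genus at least two, and the images of the
nonseparating simple loops of $S$, based at a point of $\partial S$, span $\End(\C^r)$.
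\end{theorem}

In rank two, irreducibility on a one-holed torus is proved in \cite[Proposition 5.2]{BGMW}. Theorem
\ref{thm3} is an analogue for surface groups of the redundancy of generating tuples, which is
studied for free groups in \cite{Ge}, \cite{CDM}. For finite quotients of surface groups see
\cite{DT}.

In Section \ref{sec:iso} we degenerate the curve to pass from algebraic conditions to subvarieties
of $\Hom(\pi,G)$ that are invariant under powers of Dehn twists. Section \ref{sec:av} shows that
averaging over the simple curves that run through $k$ handles reduces errors by a factor exponential
in $k$. This is the source of the logarithm in our bounds, and it leads to Theorem \ref{thm3} in
Section \ref{sec:irr}. In Section \ref{sec:inv} we use Theorem \ref{thm3} to determine the invariant
subvarieties.

Several ideas are borrowed from other subjects. The averaging is a form of the random subproducts of
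\cite{BLS}. Proposition \ref{prop:span} combines the linear algebra proof of Bollob\'as' theorem on
set pairs \cite{Bo} with repeated doubling as in \cite{FS}. The use of Lemma \ref{lem:gibbs} follows
the stability method of \cite{BE}. Lemma \ref{lem:keel} is a variant of an example of Keel
\cite[\S3]{Ke}.

\section{Isomonodromic deformations}\label{sec:iso}

\subsection{Twisting the monodromy}

Fix an algebraic condition $Z$ and an algebraic subgroup $G\subset\GL(r,\C)$. Let
$$\mathcal R_Z\,\subset\,\Hom(\pi,G)$$
be the set of representations whose universal isomonodromic deformation satisfies $Z$ for all $t$.
By relative GAGA \cite{Ha}, a holomorphic family of triples is locally pulled back from an algebraic
one, so $Z$ cuts out a closed analytic subset of its base. Hence $\mathcal R_Z$ is closed in the
classical topology. It is invariant under conjugation and under the mapping class group
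$\Mod(\Sigma,x)$.

Let $\gamma\subset\Sigma\setminus\{x\}$ be a nonseparating simple closed curve. Then $\pi$ is an HNN
extension of $\pi_1(\Sigma\setminus\gamma)$ with a stable letter $b$, and the Dehn twist
$\tau_\gamma$ sends $b$ to $b\gamma$. If $\sigma\in\Hom(\pi,G)$ and $h\in G$ commutes with
$\sigma(\gamma)$, let $\sigma_h$ be the representation that agrees with $\sigma$ on
$\pi_1(\Sigma\setminus\gamma)$ and sends $b$ to $\sigma(b)h$. The next statement is a nonlinear
analogue of Schlesinger's density theorem for regular singular points.

\begin{proposition}\label{prop:twist}
If $\sigma\in\mathcal R_Z$, then $\sigma_h\in\mathcal R_Z$ for every $h$ in the Zariski closure
$D(\sigma)$ of the group generated by $\sigma(\gamma)$.
\end{proposition}

\begin{proof}
Fix $t$ and an annulus with analytic boundary around $\gamma$ in $X_t$. Replacing it by the neck
$\{uv=q,\ |u|,|v|<1\}$ gives a projective family of stable curves over the disc $|q|<1$, one of whose
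fibers is $X_t$. Write $\sigma(\gamma)=e^{2\pi i\Lambda}$, where $\Lambda$ is a polynomial in
$\sigma(\gamma)$ whose eigenvalues have real parts in $[-\frac12,\frac12]$. At the two ends of
$X_t\setminus\gamma$ choose holomorphic frames $e$ and $e'$ such that $eu^\Lambda$ and
$e'v^{-\Lambda}$ give the same flat frame on the annulus of $X_t$. For $q\neq0$ and an invertible
matrix $s$ commuting with $\Lambda$, glue over the neck by $e'=es$. The resulting connection has
monodromy $\sigma_h$ when $s=hq^\Lambda$, for a suitable naming of the two ends.

Let $B$ be the Zariski closure of the set of triples $(q,qs,qs^{-1})$. Over a neighborhood of the
origin of $B$, our bundles extend to a coherent sheaf on the family of stable curves: on the neck,
take the sheaf generated by $ue$ and $ve'$. Since $ve'=u^{-1}e(qs)$ and $ue=v^{-1}e'(qs^{-1})$, this
sheaf is freely generated by $e$ where $u\neq0$ and by $e'$ where $v\neq0$. The relative connection
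extends to it, with values in the relative dualizing sheaf. By relative GAGA all these data are
algebraic over $\mathcal O_{B,0}$. Therefore, near the origin and away from $q=0$, the condition $Z$
is defined by finitely many functions $F\in\mathcal O_{B,0}$.

Put $s=hq^\Lambda$ with $q>0$ small. Each coordinate of $(q,qs,qs^{-1})$ is a finite linear
combination of terms $q^\nu(\log q)^j$ with $\mathrm{Re}\,\nu\geq\frac12$. So there is a convergent
expansion
$$F(q,\,hq^{1+\Lambda},\,h^{-1}q^{1-\Lambda})\,=\,\sum_{\nu,j}c_{\nu,j}(h)\,q^\nu(\log q)^j\,.$$
Only finitely many terms have $\mathrm{Re}\,\nu$ below a given bound, and each $c_{\nu,j}$ is a
regular function of $h$. For $h=\sigma(\gamma)^n$ we have
$\sigma_h=\sigma\circ\tau_\gamma^n\in\mathcal R_Z$, so all the coefficients vanish. They therefore
vanish on $D(\sigma)$. Thus, for $h\in D(\sigma)$, the connection with monodromy $\sigma_h$
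satisfies $Z$ for all small $q>0$. By analytic continuation in $\log q$, it satisfies $Z$ on $X_t$.
\end{proof}

\subsection{Twist invariant subvarieties}

Call a closed irreducible subvariety of $\Hom(\pi,G)$ \emph{twist invariant} if it is stable under
conjugation by the identity component $G^\circ$ and, for every nonseparating $\gamma$, under some
positive power of $\tau_\gamma$.

\begin{corollary}\label{cor:Y}
Every $\rho\in\mathcal R_Z$ lies on a twist invariant subvariety contained in $\mathcal R_Z$.
\end{corollary}

\begin{proof}
Choose a closed irreducible subvariety $Y$ of maximal dimension with $\rho\in Y\subset\mathcal R_Z$.
By maximality it is stable under $G^\circ$. Let $\widetilde Y\subset Y\times G$ be the Zariski
closure of the union of the graphs of the maps $\sigma\mapsto\sigma(\gamma)^n$, $n\in\mathbb Z$.
Each component of $\widetilde Y$ dominates $Y$. The fiber over a very general $\sigma$ is
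$D(\sigma)$, because at such a point the linear conditions for a polynomial of given degree to vanish
at all $\sigma(\gamma)^n$ have their generic rank. These fibers are dense in $\widetilde Y$ for the
classical topology. By Proposition \ref{prop:twist}, the map $(\sigma,h)\mapsto\sigma_h$ sends
$\widetilde Y$ into $\mathcal R_Z$. Its image is constructible, so the Zariski closure of
$\bigcup_n\tau_\gamma^nY$ lies in $\mathcal R_Z$. By maximality, $Y$ is one of the finitely many
components of this closure, and $\tau_\gamma$ permutes them.
\end{proof}

\section{Averaging over simple curves}\label{sec:av}

In this section and the next, $\Sigma$ is a compact connected oriented surface of genus $g$, possibly
with boundary, and $x$ is an interior point. Mapping classes fix the boundary pointwise. We use the
change of coordinates principle of \cite[\S1.3]{FM} freely.

\subsection{Blocks and bouquets}

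A \emph{block} is a connected subsurface $S$ of positive genus $g(S)$ with one boundary component.
It is \emph{based} if $x\in\partial S$. We write $\Sigma\setminus S$ for the closure of its
complement. A \emph{bead} on a simple arc or loop is a block that meets it in a single nonseparating
arc of the block.

A \emph{bouquet} is a cyclically ordered list of based blocks and simple loops at $x$ with the
following properties. The members meet only at $x$, and their union has connected complement. Near
$x$ they occupy disjoint sectors in counterclockwise order. Each loop leaves along the first side of
its sector and returns along the second. We need three standard facts.
\begin{enumerate}
\item[(B1)] Two bouquets with the same list of types (loop, or block of a given genus) are related
by an element of $\Mod(\Sigma,x)$. This includes cyclic rotations of the list.
\item[(B2)] Omitting a member, or replacing two consecutive loops by their product, gives a bouquet.
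\item[(B3)] If $S$ is based and $g(S)<g$, then $\pi_1(\Sigma\setminus S)$ is generated by at most
$b_1(\Sigma)$ loops $w$ such that $(w,S)$ is a bouquet.
\end{enumerate}

For a based block $S$, let $\mathcal L(S)$ be the set of nonseparating simple loops in $S$, oriented
as in a bouquet. It generates $\pi_1(S)$. Call $S$ \emph{good} for a representation $\rho$ on $V$ if
$\rho(\mathcal L(S))$ spans $\End(V)$. This makes sense for any block, since moving the base point
only conjugates $\rho$. A block that contains a good block is good.

Until the end of Section \ref{sec:irr} we use the following notation. The number $R$ is larger than
a suitable absolute constant, $\ell=\log R$, and implied constants are absolute. We assume
$b_1(\Sigma)\leq R$. The vector space $V$ has dimension $r\leq R$ over the algebraic closure of a
finite field. Every $\Mod(\Sigma,x)$-orbit $\Omega$ in $\Hom(\pi_1(\Sigma),\GL(V))$ is then finite.
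We fix one, and let $\rho$ be a uniformly random element of it. By (B1), the law of the restriction
of $\rho$ to a bouquet depends only on the list of types.

\subsection{Iterated midpoints}

Put $\theta=\sqrt3/2$.

\begin{lemma}\label{lem:mid}
Let $f_0$ be a map from the subsets of $\{1,\dots,n\}$ to a $\mathrm{CAT}(0)$ space. For
$I\subset\{k+1,\dots,n\}$, let $f_k(I)$ be the midpoint of $f_{k-1}(I)$ and $f_{k-1}(I\cup\{k\})$.
Assume that there are numbers $\delta_0,\dots,\delta_{n-1}$ with
\begin{align*}
d\big(f_k(I),f_k(I\cup\{k+1\})\big)&=\delta_k&&\text{for } I\subset\{k+2,\dots,n\},\\
d\big(f_k(\emptyset),f_k(I)\big)&=\delta_k&&\text{for }\emptyset\neq I\subset\{k+1,\dots,n\}.
\end{align*}
Then $\delta_k\leq2\theta^k\delta_0$ and $d(f_0(\emptyset),f_k(\emptyset))\leq\delta_0$.
\end{lemma}

\begin{proof}
The midpoint $m$ of $a$ and $b$ satisfies
$d(z,m)^2\leq\frac12d(z,a)^2+\frac12d(z,b)^2-\frac14d(a,b)^2$. Iterating this with
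$z=f_k(\emptyset)$ gives, for $k<j\leq n$,
$$d\big(f_k(\emptyset),f_j(\emptyset)\big)^2\,\leq\,\delta_k^2-\tfrac14(\delta_k^2+\dots+\delta_{j-1}^2)\,.$$
This contains the second assertion. It also shows that $s_k=\sum_{i\geq k}\delta_i^2$ satisfies
$s_k\leq4\delta_k^2=4(s_k-s_{k+1})$. Hence $s_{k+1}\leq\frac34s_k$, which gives the first.
\end{proof}

\subsection{Almost invariant filtrations}

Let $W$ be a representation of $\GL(V)$ of dimension at most $R^2$. For subspaces of $W$ put
$d(U,U')=\dim(U+U')-\dim(U\cap U')$. A \emph{filtration} $y$ is a decreasing left continuous family of
subspaces $(y_s)_{s>0}$ which vanishes for large $s$. It is given by a basis $(e_i)$ and
\emph{weights} $y^i\geq0$, with $y_s$ spanned by the $e_i$ such that $y^i\geq s$. Functions such as
$\sqrt y$ are applied to the weights, and $\tr y=\sum y^i$. Any two filtrations admit a common basis.
Let $d_1$ and $d_2$ be the $\ell^1$ and $\ell^2$ distances between their weights in such a basis. Then
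$$d_1(y,y')\,=\,\int_0^\infty d(y_s,y'_s)\,ds\,\leq\,R\,d_2(y,y')\,.$$
The metric $d_2$ is $\mathrm{CAT}(0)$, with midpoints obtained by averaging weights. Indeed, the
filtrations form a convex subset of the vectorial Tits building of $\GL(W)$; see \cite{Co} and
\cite[II.3, II.10A]{BH}.

Let $S$ be a based block, and let $u$ be a filtration that is a function of $\rho|_{\pi_1(S)}$. Put
$$\mathcal E(u)\,=\,\Ex\,d_2(u,\rho(w)u)^2\,,$$
where $(w,S)$ is a bouquet. By (B1) this does not depend on $w$.

\begin{lemma}\label{lem:smooth}
Assume that the weights of $u$ are at most $1$. Let $T\supset S$ be a based block with
$g(S)+100\ell\leq g(T)<g$. Then there is a random filtration $u'$, with weights at most $1$, such that
$\Ex\,d_2(u,u')^2\leq\mathcal E(u)$ and
$$\int_0^1\Prob\big(u'_s\text{ is not invariant under }\pi_1(\Sigma\setminus T)\big)\,ds\,\leq\,R^{-10}\,.$$
\end{lemma}

\begin{proof}
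Let $k=\lceil100\ell\rceil$ and choose a bouquet $(w_k,\dots,w_1,S)$ in $T$. Let $w_{k+1}$ be any loop
such that $(w_{k+1},T)$ is a bouquet. Write $w_I$ for the product of the $w_i$, $i\in I$, in
decreasing order. Random filtrations form a $\mathrm{CAT}(0)$ space for the metric
$(\Ex\,d_2^2)^{1/2}$. In this space take $f_0(I)=\rho(w_I)u$. Then $f_j(I)=\rho(w_I)f_j(\emptyset)$,
and $f_j(\emptyset)$ depends only on the restriction of $\rho$ to $(w_j,\dots,w_1,S)$. So (B1) and (B2)
give the hypotheses of Lemma \ref{lem:mid}, with $\delta_0^2=\mathcal E(u)\leq R^2$. The filtration
$u'=f_k(\emptyset)$ does not depend on $w_{k+1}$. It satisfies the first inequality, and
$\Ex\,d_1(u',\rho(w_{k+1})u')\leq2R^2\theta^k\leq R^{-11}$. Now sum over the generators given by (B3).
\end{proof}

\subsection{Moving a block}

We next apply Lemma \ref{lem:mid} in Hilbert space. Let $F$ be a block, cut by an arc into two blocks
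$F_1$ and $F_2$. Let $J\subset\partial F$ be an interval around one endpoint of this arc. Two disjoint
arcs in $F$ with endpoints on $J$ are \emph{linked} if their endpoints alternate. A \emph{handle} is
a regular neighborhood of the union of $J$ and two linked arcs, up to isotopy.

\begin{lemma}\label{lem:handle}
Assume $g(F_1),g(F_2)\geq3k+1$. Let $\xi$ be an equivariant map from the set of handles to the unit
ball of a unitary representation of $\Mod(F)$. Let $\eta$ be a vector in the unit ball fixed by
$\Mod(F_1)$ and $\Mod(F_2)$. If the arcs of the handle $H_i$ lie in $F_i$, then
$$|\langle\eta,\,\xi(H_1)-\xi(H_2)\rangle|\,\leq\,48\,\theta^k\,.$$
\end{lemma}

\begin{proof}
Fix an arc $c$. For $\gamma$ linked with $c$, write $\xi_\gamma$ for the value of $\xi$ on the handle
they define. All beads below have genus $k$ and miss $c$. For a bead $B$, let $\Pi_B$ be the orthogonal
projection onto the vectors fixed by $\Mod(B)$.

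Suppose first that $\gamma$ has a bead $B$. Let $\gamma\#w$ be its band sum with a homologically
nontrivial simple closed curve $w$, where $w$ and the band lie in the complement of
$c\cup\gamma\cup B$. We claim that
\begin{equation}\label{detour}
\|\Pi_B(\xi_\gamma-\xi_{\gamma\#w})\|\,\leq\,8\,\theta^k\,.
\end{equation}
Orient $\gamma$ so that the band comes after $B$. Write $\gamma=\gamma_0\#w_1\#\cdots\#w_k$, where
$\gamma_0$ runs along $\partial B$ instead of crossing $B$, and the $w_i\subset B$ are disjoint and
homologically independent. We can take their bands in this order along $\gamma_0$, and on the same
side as the band of $w_{k+1}=w$. Call an arc with $j$ disjoint, homologically independent curves
attached in this way a comb of length $j$. Combs of the same length, with the same endpoints and the
same side, are related by a mapping class fixing $c$.

Let $f_0(I)$ be the value of $\xi$ on the band sum of $\gamma_0$ with the $w_i$, $i\in I$. For
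$I\neq\emptyset$ this is the band sum with a single curve $w_I$. The two distances in Lemma
\ref{lem:mid}, at index $j$, are obtained by the same formula from the combs
$(\gamma_0\#w_I;w_1,\dots,w_{j+1})$ and $(\gamma_0;w_1,\dots,w_j,w_I)$. So the lemma applies, and
$\|f_k(\emptyset)-f_k(\{k+1\})\|\leq4\theta^k$. The arcs $\gamma_0\#w_I$ with
$\emptyset\neq I\subset\{1,\dots,k\}$ all lie in the $\Mod(B)$-orbit of $\gamma$. Hence
$\Pi_Bf_k(\emptyset)$ and $\Pi_Bf_k(\{k+1\})$ are within $2^{1-k}$ of $\Pi_B\xi_\gamma$ and
$\Pi_B\xi_{\gamma\#w}$ respectively. This proves \eqref{detour}.

Next let $\gamma$ and $\gamma'$ both be linked with $c$, with beads $B$ and $B'$, and suppose that
$\gamma\cup B$ and $\gamma'\cup B'$ are disjoint. The frontier of a neighborhood of $J\cup c$ consists
of an arc and a circle, and $\gamma,\gamma'$ join the two. Sliding their endpoints does not change the
handles. So we may assume that $\gamma$ and $\gamma'$ have the same endpoints, with $\gamma'$ on the
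left of $\gamma$ at both ends. Then there is an arc in the complement of the whole configuration from
the left side of $\gamma$, after $B$, to the right side of $\gamma'$, before $B'$. Let $\gamma''$ follow
$\gamma$, then this arc, then $\gamma'$. It is a band sum of $\gamma$ with a curve having the bead $B'$,
and also a band sum of $\gamma'$ with a curve having the bead $B$. Applying \eqref{detour} twice, we get
\begin{equation}\label{two}
\|\Pi_B\Pi_{B'}(\xi_\gamma-\xi_{\gamma'})\|\,\leq\,16\,\theta^k\,.
\end{equation}

Finally, label eight points of $J$ in order. Choose disjoint arcs $c_2,c_1\subset F_1$ with endpoints
$(1,3)$, $(2,4)$, and $c_5,c_4\subset F_2$ with endpoints $(5,7)$, $(6,8)$. Let $c_3$ run parallel to
$c_1$ and then to $c_5$, from just before $2$ to just after $7$. The five arcs are disjoint, and $c_i$
is linked with $c_{i+1}$. They use genus one in each $F_i$. Use the remaining genus to insert a separate
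bead in each arc, three in $F_1$ and two in $F_2$. The vector $\eta$ is fixed by all five projections.
Apply \eqref{two} with $c=c_2,c_3,c_4$ to pass from the handle of $(c_1,c_2)$ to that of $(c_4,c_5)$.
These are equivalent to $H_1$ and $H_2$ under $\Mod(F_1)$ and $\Mod(F_2)$.
\end{proof}

\begin{lemma}\label{lem:move}
Put $e=3k+1$. Let $P\subset T\subset Q$ be blocks in the interior of a connected surface $F$, with
$g(T)-g(P)=g(Q)-g(T)=e$ and $g(F)\geq g(Q)+g(T)+e$. Let $T'$ be a block of genus $g(T)$ disjoint from
$Q$. Let $\eta$ and $\xi$ be equivariant maps, from nested pairs of blocks and from blocks respectively,
to the unit ball of a unitary representation of $\Mod(F)$. Then
$$|\langle\eta(P,Q),\,\xi(T)-\xi(T')\rangle|\,\leq\,96\,g(T)\,\theta^k\,.$$
\end{lemma}

\begin{proof}
In a planar surface, draw $P\subset Q$ as concentric discs and $T$ as a finger that reaches from outside
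$Q$ into $P$. This gives six cells. Add genus to the cells, and record it in a matrix. The rows correspond
to $P$, $Q\setminus P$ and the outside of $Q$, and the columns to the inside and outside of $T$. The number
$\langle\eta(P,Q),\xi(T)\rangle$ depends only on this matrix. With $p=g(P)$ and $z=g(F)-g(Q)$, we pass
through the matrices
$$\begin{pmatrix}p&0\\e&e\\0&z\end{pmatrix},\qquad
\begin{pmatrix}0&p\\e&e\\p&z-p\end{pmatrix},\qquad
\begin{pmatrix}0&p\\0&2e\\p+e&z-p-e\end{pmatrix}.$$
After an isotopy of $T$, the first and the last describe the two positions in the statement.

We use two moves. The first takes a handle of $P$ from the inside of $T$ to the outside. Here Lemma
\ref{lem:handle} applies at a point of $\partial P\cap\partial T$, with the roles of $\xi$ and $\eta$
exchanged; the blocks $F_i$ are formed from the two cells of the middle row and the handle being moved.
The second move takes a handle of $T$ from $Q\setminus P$ to the outside of $Q$. Here Lemma
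\ref{lem:handle} applies at a point of $\partial Q\cap\partial T$, using the two lower cells of the second
column and the handle being moved. Alternating the moves $p$ times gives the middle matrix, and $e$ more
moves of the second kind give the last one. At each step both $F_i$ can be taken of genus at least $e$.
There are at most $2g(T)$ steps.
\end{proof}

\section{Irreducibility on small subsurfaces}\label{sec:irr}

For a connected subsurface $F\ni x$, let $A(F)\subset\End(V)$ be the linear span of $\rho(\pi_1(F))$.

\subsection{Spanning by complements of blocks}

Put $p=\lceil\log_2(2R^2)\rceil$ and $n_0=p^2+2$.

\begin{proposition}\label{prop:span}
Let $T_1,\dots,T_{n_0}\subset\Sigma\setminus\{x\}$ be disjoint blocks of genus $t\geq\ell^6$, and assume
$g\geq5n_0t$. With probability at least $1-R^{-10}$,
$$A(\Sigma)\,=\,A(\Sigma\setminus T_1)+\dots+A(\Sigma\setminus T_{n_0})\,.$$
\end{proposition}

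\begin{proof}
For any system $\mathbf T$ of $n_0$ disjoint blocks missing $x$, and $K\subset\{1,\dots,n_0\}$, put
$A^K(\mathbf T)=A(\Sigma\setminus\bigcup_{j\in K}T_j)$. Let $B_{q,m}(\mathbf T)$ be the span of the products
$A^KA^L$ with $|K|=|L|=q$ and $|K\cap L|\geq m$. Call a pair with $|K|=|L|=q$ and $|K\cap L|=m$
\emph{essential} for $\mathbf T$ if $A^KA^L\not\subset B_{q,m+1}$.

Fix $K\cap L$ and $K\cup L$, with $q-m\geq p$. There are $\binom{2(q-m)}{q-m}\geq2r^2$ pairs with this
intersection and union. We claim that at most half of them are essential. For each essential pair
$(K_i,L_i)$ choose $a_i\in A^{K_i}$ and $b_i\in A^{L_i}$ with $a_ib_i\notin B_{q,m+1}$. For $i\neq j$ we have
$|K_i\cap L_j|>m$, so $a_ib_j\in B_{q,m+1}$. Hence the $a_i$ are linearly independent, which proves the claim.

Now put $e=3k+1$. Take systems $\mathbf P\subset\mathbf T\subset\mathbf Q$ of blocks of genus $t'-e$, $t'$
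and $t'+e\leq2t$, and a system $\mathbf T'$ of genus $t'$ disjoint from $\mathbf Q$. Fix $(K,L)$ with
$q-m\geq p$. Let $\eta\in L^2(\Omega)$ be the indicator function of the event
\begin{equation}\label{bad}
A^K(\mathbf Q)A^L(\mathbf Q)\,\not\subset\,B_{q,m+1}(\mathbf P)\,,
\end{equation}
and let $\xi(\mathbf T)$ be that of the event that $(K,L)$ is essential for $\mathbf T$. The algebras grow
when the blocks shrink, so $\eta\leq\xi(\mathbf T)$. Apply Lemma \ref{lem:move} to one block at a time. This
gives
$$\Ex\,\eta\,=\,\langle\eta,\xi(\mathbf T)\rangle\,\leq\,\langle\eta,\xi(\mathbf T')\rangle+O(n_0R\,\theta^k)\,.$$
The blocks of $\mathbf T'$ can be permuted by mapping classes that fix $\mathbf Q$ pointwise, and these fix
$\eta$. So the claim gives $\langle\eta,\xi(\mathbf T')\rangle\leq\frac12\Ex\,\eta$. Thus \eqref{bad} has
probability $O(n_0R\,\theta^k)$.

Let $k$ be a large constant multiple of $\ell^2$. Choose systems
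$\mathbf T^0\supset\mathbf T^1\supset\dots\supset\mathbf T^{pn_0}$, ending with the given one, such that the
genus drops by $2e$ at each step. All the genera are at most $t+O(\ell^5)\leq2t$. There are at most
$pn_04^{n_0}$ events \eqref{bad} for consecutive systems, so with probability at least $1-R^{-10}$ none of
them occurs. In that case $B_{q,m}(\mathbf T^i)\subset B_{q,m+1}(\mathbf T^{i+1})$ whenever $m\leq q-p$. Put
$C_q=\sum_{|K|=q}A^K$. Since $A^KA^L\subset A^{K\cap L}$, we obtain
$$C_q(\mathbf T^i)\cdot C_q(\mathbf T^i)\,\subset\,C_{q-p}(\mathbf T^{i+n_0})\,.$$
The space $C_{n_0-1}(\mathbf T^0)$ contains the identity, and it generates $A(\Sigma)$ by van Kampen's theorem.
As $2^p\geq r^2$, its $2^p$-th power is $A(\Sigma)$. Squaring $p$ times gives
$A(\Sigma)=C_1(\mathbf T^{pn_0})$.
\end{proof}

\subsection{The filtration attached to a family of subspaces}

For a filtration $y$ of $W$ and a subspace $N$, put
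$$m(y,N)\,=\,\int_0^\infty\dim\big(y_s/(y_s\cap N)\big)\,ds\,.$$
This function of $y$ is $1$-Lipschitz for $d_1$. Let $m(y,\mu)$ be its mean for a finitely supported
probability measure $\mu$ on subspaces. Fix $\beta>0$ and define
$$\Phi_\mu(y)=\tr(y-y\log y)-\beta\,m(y,\mu)\,,\qquad d_H(y,y')=d_2(\sqrt y,\sqrt{y'})\,.$$
The Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
d_1^2\leq2(\tr y+\tr y')\,d_H^2\,,\qquad d_1\leq2\sqrt{\tr y}\;d_H+d_H^2\,.
\end{equation}

\begin{lemma}\label{lem:gibbs}
The function $\Phi_\mu$ has a unique maximum point $y_\mu$. Its weights are at most $1$, and:
\begin{enumerate}
\item $\Phi_\mu(y_\mu)-\Phi_\mu(y)\geq d_H(y,y_\mu)^2$ for all $y$;
\item $\Phi_\mu(y_\mu)=\tr y_\mu$;
\item if $\|\mu-\mu'\|_1\leq\kappa\leq1/(3\beta)$, then $d_1(y_\mu,y_{\mu'})\leq3\beta\kappa\tr y_\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Truncating the weights at $1$ increases $\Phi_\mu$. Moreover, $\Phi_\mu$ depends on the underlying flag only
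through finitely many dimensions. So a maximum point $y_\mu$ exists. Its weights $b_i$ are positive, because
$-y\log y$ has infinite slope at $0$.

Take a basis adapted to both $y_\mu$ and $y$, and let $a_i$ be the weights of $y$. By the greedy algorithm,
$m(y,N)$ is the largest total weight of a set of basis vectors that is independent in $W/N$. It is therefore
convex in the weights. The first order condition at the maximum now gives
$$\Phi_\mu(y_\mu)-\Phi_\mu(y)\,\geq\,\sum_i\big(a_i\log(a_i/b_i)-a_i+b_i\big)\,\geq\,\sum_i(\sqrt{a_i}-\sqrt{b_i})^2\,.$$
This proves (1) and uniqueness. For (2), differentiate $\Phi_\mu(\lambda y_\mu)$ at $\lambda=1$.

For (3), add the inequalities (1) for $\mu$ and $\mu'$. The distances between $y_\mu$ and $y_{\mu'}$ then
satisfy $2d_H^2\leq\beta\kappa\,d_1$. By \eqref{CS}, $d_1\leq\beta\kappa(\tr y_\mu+\tr y_{\mu'})$. The two traces
differ by at most $d_1$, so $\tr y_{\mu'}\leq2\tr y_\mu$, and (3) follows.
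\end{proof}

\subsection{Induction on the rank}

We fix the parameters
\begin{gather*}
\beta=200\ell,\qquad\varepsilon=(2000n_0)^{-2},\qquad K=\lceil9\ell/\varepsilon\rceil,\\
n=\lceil12\beta^2K/\varepsilon\rceil,\qquad a=\lceil2000n\ell\rceil,\qquad g_1=10n_0na\,.
\end{gather*}
Thus $n=O(\ell^{11})$, $a=O(\ell^{12})$ and $g_1=O(\ell^{25})$.

\begin{proposition}\label{prop:good}
Assume that $\rho$ is irreducible, $r\leq2^j$ and $g\geq g_1+2aj$. Then a given block of genus $a$ is good
with probability at least $1-1/(2n)$.
\end{proposition}

The case $j=0$ is clear. Let $j\geq1$, and assume the proposition for $j-1$ and for all surfaces with
$b_1\leq R$. We first prove a weaker statement, under the hypotheses of the proposition.

\begin{lemma}\label{lem:tail}
If $T$ is a block of genus $2a$, then $\rho$ is irreducible on $\Sigma\setminus T$ with probability at least
$1-R^{-5}$.
\end{lemma}

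\begin{proof}
We may assume $x\notin T$. Suppose that the statement fails. After passing to the dual if necessary, the
following event has probability at least $R^{-5}/2$: the restriction of $\rho$ to $\Sigma\setminus T$ has an
irreducible subrepresentation $M$ with $\dim M\leq r/2$.

\emph{The subspaces $N_J$.} Let $\GL(V)$ act on $W=V\otimes V$ through the first factor, and let $\iota$
exchange the factors. For a nonempty set $J$ of based blocks put
$$N_J\,=\,\sum M\otimes M\,,$$
where $M$ runs over the subspaces of dimension at most $r/2$ that are invariant and irreducible under
$\pi_1(S)$ for every $S\in J$. The subspace $N_J$ decreases as $J$ grows. It is invariant under $\iota$, and
under $\pi_1(S)$ for $S\in J$. Suppose that the irreducible representations of $\pi_1(S)$ of dimension
$m_i\leq r/2$ occur in the socle of $V$ with multiplicities $k_i$. Then
\begin{equation}\label{dimN}
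\dim N_J\,\leq\,\sum_im_i^2\,\frac{k_i(k_i+1)}2\,\leq\,\frac34\,r^2\,.
\end{equation}

A \emph{row} is a bouquet $\mathbf S$ of $n$ blocks of genus $a$. For $1\leq k\leq K$, let $\mu_k(\mathbf S)$
be the mean of the point masses at the $N_J$, where $J$ runs over the $n$ cyclic intervals of length $k$ in
$\mathbf S$. Let $y_k(\mathbf S)$ be the associated filtration, and put $D_k=\Ex\tr y_k(\mathbf S)$. We claim
that
\begin{equation}\label{Dk}
R^{-5}/4\,\leq\,D_k\,\leq\,R^2\,.
\end{equation}
Place $\mathbf S$ in $\Sigma\setminus T$. On each $\Mod(\Sigma\setminus T,x)$-orbit in the event above, $M$ can
be chosen constant. By the induction hypothesis, with conditional probability at least $\frac12$ it is
irreducible on all $n$ blocks. Then all the $N_J$ contain a common line. Giving this line weight $1$ shows
that the maximum of $\Phi_{\mu_k(\mathbf S)}$ is at least $1$. So Lemma \ref{lem:gibbs}(2) gives \eqref{Dk}.

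\emph{The filtration hardly depends on the row.} Fix a bouquet of blocks $T_1,\dots,T_{n_0}$ of genus $2na$,
and a row $\mathbf S^i$ in each $T_i$. Let $\mathbf S$ be one of these rows, and let $J$ be a set of $k$ blocks
from the other rows. Replacing the first $k$ blocks of $\mathbf S$ by $J$ gives a row $\mathbf S'$ in which $J$
is a cyclic interval. We have $\|\mu_k(\mathbf S)-\mu_k(\mathbf S')\|_1\leq4k/n$. By (B1),
$$\Ex\,m(y_k(\mathbf S'),N_J)\,=\,\Ex\,m(y_k(\mathbf S),\mu_k(\mathbf S))\,.$$
By Lemma \ref{lem:gibbs}(3), replacing $\mathbf S'$ by $\mathbf S$ on the left changes it by at most
$12\beta kD_k/n\leq\varepsilon D_k/\beta$. Hence, if $\nu$ is any fixed average of point masses at such
subspaces $N_J$, then
\begin{equation}\label{gen}
\Ex\,\Phi_\nu(y_k(\mathbf S))\,\geq\,(1-\varepsilon)D_k\,.
\end{equation}
By \eqref{Dk} there is a $k<K$ with $D_{k+1}\geq(1-\varepsilon)D_k$. Fix it, and write $D=D_k$,
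$\mu=\mu_k(\mathbf S^1)$ and $y=y_k(\mathbf S^1)$. From \eqref{gen} and Lemma \ref{lem:gibbs} we get
\begin{equation}\label{can}
\Ex\,d_H(y,y_k(\mathbf S^i))^2\,\leq\,\varepsilon D\,.
\end{equation}
Lemma \ref{lem:gibbs}(2) also says that $\beta m(y,\mu)=-\tr(y\log y)$. Let $N=N_J$ for one interval $J$ of
length $k$ in $\mathbf S^1$. Jensen's inequality gives
\begin{equation}\label{inN}
\Ex\,m(y,N)\,=\,\Ex\,m(y,\mu)\,\leq\,\beta^{-1}D\log(R^2/D)\,\leq\,D/25\,.
\end{equation}

\emph{The filtration is almost invariant.} Let $S_0$ be a block of $\mathbf S^2$. Define $\nu$ like $\mu$, with
each $N_J$ replaced by $N_{J\cup\{S_0\}}$. By uniqueness, $y_\nu$ is invariant under $\pi_1(S_0)$. Moreover,
$$\Phi_\mu(y_\nu)\,\geq\,\Phi_\nu(y_\nu)\,\geq\,\Phi_\nu(y_{k+1}(\mathbf S^3))\,.$$
So \eqref{gen}, for $k+1$, gives $\Ex\,d_H(y,y_\nu)^2\leq D-(1-\varepsilon)D_{k+1}\leq2\varepsilon D$. Regard
$\sqrt y$ as a function of the restriction of $\rho$ to the block of genus $na$ formed by $\mathbf S^1$. Using a
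loop in $S_0$, we find $\mathcal E(\sqrt y)\leq8\varepsilon D$. By (B1), the same bound holds for every row.

Apply Lemma \ref{lem:smooth} to $\sqrt{y_k(\mathbf S^i)}$ and $T_i$, and square the result to get a filtration
$z^i$. By \eqref{can} we have $\Ex\,d_H(y,z^i)^2\leq16\varepsilon D$, and hence by \eqref{CS}
\begin{equation}\label{close}
\Ex\,d_1(y,z^i)\,\leq\,24\sqrt\varepsilon\,D\,.
\end{equation}
For $(\rho,s)$ outside a subset of $\Omega\times[0,1]$ of measure $O(n_0R^{-10})$, two things hold. Each $z^i_s$
is invariant under $A(\Sigma\setminus T_i)$. Also $\End(V)=\sum_iA(\Sigma\setminus T_i)$, by Proposition
\ref{prop:span} applied to the $T_i$ pushed off $x$.

\emph{The contradiction.} For such a pair $(\rho,s)$, put $U=(\End(V)\otimes1)\bigcap_iz^i_s$. Then
$\bigcap_iz^i_s\subset U\subset\sum_iz^i_s$, so
$$\Delta\,:=\,d(U,y_s)\,\leq\,\sum_id(z^i_s,y_s)\,.$$
We have $U=V\otimes V'$ for a subspace $V'$ of some dimension $v$. If $v\leq7r/8$, then
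$d(U,\iota U)=2v(r-v)\geq\frac14\dim U$. Otherwise $\dim(U/(U\cap N))\geq\frac17\dim U$ by \eqref{dimN}. In both
cases
$$\dim U\,\leq\,7\,d(U,\iota U)+7\dim(U/(U\cap N))\,.$$
By uniqueness $\iota y=y$, so $d(U,\iota U)\leq2\Delta$. It follows that
$$\dim y_s\,\leq\,22\Delta+7\dim(y_s/(y_s\cap N))\,.$$
Integrate over $\Omega\times[0,1]$, using $\dim y_s\leq R^2$ on the exceptional set. By \eqref{inN} and
\eqref{close},
$$D\,\leq\,528\,n_0\sqrt\varepsilon\,D+\tfrac7{25}D+O(n_0R^{-8})\,\leq\,\tfrac35D+O(n_0R^{-8})\,.$$
This contradicts \eqref{Dk}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:good}]
Choose based blocks $S_i$ of genus $2i+1$, for $0\leq i\leq b=\lfloor(a-1)/2\rfloor$, such that $S_{i+1}$
contains a bouquet $(w,S_i,w')$. Let $B_i$ be the span of $\rho(\mathcal L(S_i))$. Then
$$B_{i+1}\,\supset\,B_i+\rho(w)B_i+B_i\,\rho(w')\,.$$
Put $x_i=\dim B_i$ and $\phi_i=\min(x_i,r^2-x_i)$. If $\phi_i>0$, let $u$ be the filtration of $\End(V)$ with
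weight $\phi_i^{-1/2}$ on $B_i$ and weight zero on a complement, and put
$\psi_i=\min\{1,(x_{i+1}-x_i)/\phi_i\}$. If $\phi_i=0$, put $u=0$ and $\psi_i=0$. For both the left and the
right action of $\GL(V)$ on $\End(V)$ we have $\mathcal E(u)\leq2\,\Ex\,\psi_i$.

Apply Lemma \ref{lem:smooth} to the two actions, with $g(T)=2a$, and call the results $u'$ and $u''$. Assume
$\phi_i>0$. By Lemma \ref{lem:tail}, outside an event of probability $O(R^{-5})$ we can find a left ideal
$I'=u'_{s'}$ and a right ideal $I''=u''_{s''}$, with $s'$ and $s''$ in the middle third of $[0,\phi_i^{-1/2}]$.
Then $d(B_i,I')\leq9\phi_i\,d_2(u,u')^2$, and similarly for $I''$. If $\dim I'=rv'$ and $\dim I''=rv''$, then
$$d(I',I'')\,=\,v'(r-v'')+v''(r-v')\,\geq\,r\min(v',r-v')\,.$$
Hence $\phi_i\leq d(B_i,I')+d(I',I'')\leq2d(B_i,I')+d(B_i,I'')$, that is,
$1\leq18\,d_2(u,u')^2+9\,d_2(u,u'')^2$. Taking expectations,
$$\Prob(S_i\text{ is not good})\,\leq\,54\,\Ex\,\psi_i+O(R^{-5})\,.$$
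At step $i$, the quantity $\log(x_i/(r^2+1-x_i))$ increases by at least $\psi_i/2$. So
$\sum_{i<b}\psi_i\leq8\ell$. Averaging over $i<b$, we find that $S_b$ fails to be good with probability at most
$432\ell/b+O(R^{-5})\leq1/(2n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $R$ be the maximum of $3r^2$ and a large absolute constant. Put $g_2=g_1+2a\lceil\log_2R\rceil$. Then
$g_2=O((\log r)^{25})$ and $g_2\leq R/6$. Choose $C$ so that $g\geq g_2$. Among the standard pairs of generators
of $\pi$, at most $r^2$ suffice to generate the algebra $\End(\C^r)$. So $\rho$ is irreducible on a block
$\Sigma'$ with $g_2\leq g(\Sigma')\leq g_2+r^2$. In particular $b_1(\Sigma')\leq R$.

The representation is defined over a finitely generated subring of $\C$. Reduce it modulo a maximal ideal
at which it stays absolutely irreducible on $\Sigma'$. By Proposition \ref{prop:good}, some element of the orbit
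of the reduction is good on nine given disjoint blocks of genus $a$. The images of these blocks under the
corresponding mapping class are good for the reduction, and hence for $\rho$.
\end{proof}

\section{Invariant subvarieties of the representation variety}\label{sec:inv}

From now on $\Sigma$ is closed again, and representations are complex.

\subsection{The tangent space of an invariant subvariety}

Let $G$ and $g$ be as in Theorem \ref{thm2}, and let $\sigma:\pi\to G$ have Zariski dense image. Put
$A=\End(\g)$. We write $\sigma(\alpha)$ also for $\Ad\sigma(\alpha)\in A$, and ``good'' refers to this irreducible
representation. By Theorem \ref{thm3} there are nine disjoint good blocks.

The group $\pi$ acts on $A$ by conjugation. Embedding $\g$ by $\mathrm{ad}$, we have $A=\g\oplus\g^\perp$ for the
trace form. Identify $\Coh_1(\Sigma,A)$ with $\Coh^1(\Sigma,A)$ by Poincar\'e duality, and let $\omega$ be the
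symplectic form on it. If $\xi\in A$ commutes with $\sigma(\alpha)$, then $\alpha\otimes\xi$ is a cycle. With a
suitable sign convention,
\begin{equation}\label{pair}
\omega(\alpha\otimes\xi,z)=\tr(\xi\,z(\alpha))\,,\qquad
\omega(\alpha\otimes\xi,\alpha'\otimes\xi')=\pm\tr(\xi\xi')\,.
\end{equation}
Here $z$ is a cocycle, and $\alpha,\alpha'$ are loops that meet only at $x$ and cross there. For $\alpha$ simple
and nonseparating and $\xi\in\g$, the class $\pm\alpha\otimes\xi$ is tangent to the twist deformation
$\sigma_{\exp(s\xi)}$ along $\alpha$ \cite{Go}.

We note that $\omega$ is nonzero on the image of $\Coh_1(S,\g)$ for every block $S$ of genus at least two.
Indeed, $\Coh_1(S,\g)$ has dimension at least $3\dim\g$, while the radical of its intersection form comes from
$\Coh_1(\partial S,\g)$.

Let $\alpha$ be a simple loop at $x$ with a good bead $B\not\ni x$. We call the $\Mod(B)$-orbit of $\alpha$ a
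\emph{pencil}, with \emph{support} $\alpha\cup B$. The images under $\sigma$ of the loops of a pencil span $A$.

\begin{lemma}\label{lem:trace}
Assume that the bead of a pencil contains disjoint blocks $B_0$ and $S$, where $B_0$ is good and $S$ contains two
disjoint good blocks. If a cocycle $z:\pi\to A$ satisfies $\tr(\sigma(\alpha)z(\alpha))=0$ for all $\alpha$ in the
pencil, then $z$ is a coboundary on $S$.
\end{lemma}

\begin{proof}
Move the base point to the boundary of the bead, so that $(B_0,S)$ is a bouquet. Put $\dot w=z(w)\sigma(w)$; this
satisfies the Leibniz rule. Up to conjugation, the pencil contains the loops $v\,w$, where $w\in\mathcal L(S)$ and
$v$ runs over a translate of $\mathcal L(B_0)$. So $\tr(\sigma(v)\dot w)=-\tr(\dot v\,\sigma(w))$. Since the
$\sigma(v)$ span $A$, there is a linear map $\partial:A\to A$ with $\dot w=\partial(\sigma(w))$ for all
$w\in\mathcal L(S)$. Let $(B_1,B_2)$ be a bouquet of good blocks in $S$. Then $\mathcal L(S)$ contains
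$\mathcal L(B_1)$, $\mathcal L(B_2)$ and their product. Hence $\partial$ is a derivation of $A$, and so it is inner.
Finally, $\mathcal L(S)$ generates $\pi_1(S)$.
\end{proof}

\begin{proposition}\label{prop:dich}
Let $Y\subset\Hom(\pi,G)$ be a twist invariant subvariety containing a representation $\rho$ with Zariski dense
image. Then either $Y=Y_\rho$, or the $G^\circ$-conjugacy class of $\rho$ is open in $Y$.
\end{proposition}

\begin{proof}
Let $\sigma$ be a very general point of $Y$. It is a smooth point of $Y$. Its image is Zariski dense, since this
amounts to countably many open conditions, all of which hold at $\rho$. For each $\alpha\in\pi$, the distinct
eigenvalues $\lambda$ of $\sigma(\alpha)$ extend to holomorphic functions on $Y$ near $\sigma$, with constant
multiplicities, and all the multiplicative relations among them persist. Let
$L\subset\Coh^1(\Sigma,\g)\subset\Coh^1(\Sigma,A)$ be the image of $T_\sigma Y$. Both $\sigma$ and $\rho$ have
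finite centralizer, so it suffices to show that $L=0$ or $L=\Coh^1(\Sigma,\g)$.

Let $\alpha$ be a nonseparating simple loop. Let $\dd_\alpha\subset\g$ be the Lie algebra of the Zariski closure of
the group generated by the semisimple part of $\sigma(\alpha)$. In terms of the spectral projectors $e_\lambda$, it
consists of the $\sum c_\lambda e_\lambda$ such that $\sum n_\lambda c_\lambda=0$ whenever
$\prod\lambda^{n_\lambda}=1$. These equations are rational, so the trace form is nondegenerate on $\dd_\alpha$. Let
$\dd'_\alpha$ be its orthogonal complement in $\C[\sigma(\alpha)]$. We claim that
\begin{equation}\label{split}
\sigma(\alpha)\in\dd_\alpha\oplus\dd'_\alpha\,,\qquad\alpha\otimes\dd_\alpha\subset L\,,\qquad
\alpha\otimes\dd'_\alpha\subset L^\perp\,.
\end{equation}
The first statement is clear, and the second follows from twist invariance. For the third, take $z\in T_\sigma Y$
and put $\zeta=\sum d\log\lambda(z)\,e_\lambda$. Then $\zeta\in\dd_\alpha$. Differentiating the traces of the powers
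of $\sigma(\alpha)$ gives $\tr(\xi z(\alpha))=\tr(\xi\zeta)$ for all $\xi\in\C[\sigma(\alpha)]$. This vanishes for
$\xi\in\dd'_\alpha$.

For a pencil $\mathcal P$, put $U(\mathcal P)=\sum_{\alpha\in\mathcal P}\dd_\alpha\subset\g$ and
$U'(\mathcal P)=\sum_{\alpha\in\mathcal P}\dd'_\alpha$. Their sum is $A$. Call two pencils \emph{transverse} if their
supports meet only at $x$ and cross there. If $\mathcal P$ and $\mathcal Q$ are transverse, then \eqref{pair} and
\eqref{split} give $U(\mathcal P)\perp U'(\mathcal Q)$ and $U(\mathcal Q)\perp U'(\mathcal P)$. Counting dimensions,
we obtain
\begin{equation}\label{UU}
U(\mathcal P)=U'(\mathcal Q)^\perp\,,\qquad\dim U(\mathcal P)=\dim U(\mathcal Q)\,.
\end{equation}

Let $S$ be the complement of a block that contains four of the nine good blocks and misses the others. Take two curves
crossing once in the first of the four, and place $x$ at the crossing. By adding beads to these curves, construct
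transverse pencils $\mathcal P$ and $\mathcal Q$ as follows. The bead of $\mathcal P$ contains $S$ and the second
block, the bead of $\mathcal Q$ is the third block, and both supports miss the fourth.

Fix $u\in\mathcal Q$, and let $u_+$ and $u_-$ be parallel copies on its two sides. Twisting $\mathcal P$ along them gives
the pencils $u\mathcal P$ and $\mathcal Pu$. Add the fourth block as a bead to $u$, from the side away from $u_+$. The
support of the resulting pencil misses $u_+$, so this pencil is transverse to both $\mathcal P$ and $u\mathcal P$. By
\eqref{UU}, $U(u\mathcal P)=U(\mathcal P)$. In the same way $U(\mathcal Pu)=U(\mathcal P)$. But $u\mathcal P$ is the
conjugate of $\mathcal Pu$ by $u$, so $U(\mathcal P)\subset\g$ is stable under $\Ad\sigma(u)$. These operators span
$\End(\g)$. Hence $U(\mathcal P)$ is $0$ or $\g$.

By Lemma \ref{lem:trace} and duality, the image of $\Coh_1(S,A)$ lies in the span of the classes
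$\alpha\otimes\sigma(\alpha)$, $\alpha\in\mathcal P$. If $U(\mathcal P)=0$, these classes lie in $L^\perp$. If
$U(\mathcal P)=\g$, then \eqref{UU} gives $U(\mathcal Q)=\g$ and $U'(\mathcal P)=\g^\perp$. In that case the projections
of these classes to $\Coh_1(\Sigma,\g)$ lie in $L$. Thus $\Coh_1(S,\g)$ maps into $L$ or into $L^\perp$.

Do this for two disjoint sets of four good blocks, obtaining $S_1$ and $S_2$. The intersection $S_1\cap S_2$ is
connected and contains the ninth block. The form $\omega$ is nonzero on the homology of that block, so the same
alternative holds for $S_1$ and $S_2$. Also $\Coh_0(S_1\cap S_2,\g)=0$, so by the Mayer--Vietoris sequence the two images
span $\Coh_1(\Sigma,\g)$. Hence $L=\Coh^1(\Sigma,\g)$ or $L=0$.
\end{proof}

\subsection{Finite orbits}

To exclude the second case of Proposition \ref{prop:dich}, we must rule out finite mapping class group orbits. For rank
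less than $\sqrt{g+1}$ this is done in \cite{LL2}. We give a different argument, which uses the conclusion of Theorem
\ref{thm3} in place of a bound on the rank.

Let $C$ be a very general curve of genus $h\geq2$. Let $P$ be the blow-up of $C^3=\{(x,y_1,y_2)\}$ along the small
diagonal, with exceptional divisor $D_0$. The strict transforms $D_1,D_2,D_3$ of $\{x=y_1\}$, $\{x=y_2\}$,
$\{y_1=y_2\}$ are pairwise disjoint.

\begin{lemma}\label{lem:keel}
A divisor $N$ on $P$ whose support misses $D_1\cup D_2$ is numerically a multiple of $D_3$.
\end{lemma}

\begin{proof}
Let $K_x,K_1,K_2$ be the pullbacks of the canonical class from the three factors. Since $C$ is very general, we can write
$$N\,\equiv\,aK_x+b_1K_1+b_2K_2+\sum_{i=0}^3d_iD_i$$
with rational coefficients. Identify $D_1$ with $C^2=\{(y_1,y_2)\}$, and let $\Delta$ denote the diagonal of $C^2$. The
classes $K_x$, $D_0$, $D_1$ restrict to $K_1$, $\Delta$, $-K_1-\Delta$ on $D_1$. So $b_2=0$ and $a+b_1=d_1=d_0$. Together
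with the same equations for $D_2$, this gives
$$N\,\equiv\,a\,f^*(K_x+\Delta)+aD_2+d_3D_3\,,$$
where $f=(x,y_1):P\to C^2$.

The Chern classes of $N$, $D_2$ and $D_3$ vanish in $\Coh^1(D_1,\Omega^1_P|_{D_1})$. It remains to show that the class of
$f^*(K_x+\Delta)$ does not. In $\Coh^1(\Delta,\Omega^1_{C^2}|_\Delta)=\Coh^1(C,K_C)^{\oplus2}$, the class of $K_x$ is
$(2h-2,0)$. By symmetry, that of $\Delta$ is $(1-h,1-h)$. Their sum is a nonzero class with coefficients in the conormal
bundle $K_C$ of $\Delta$. The conormal bundle of $D_1$ is $K_1+\Delta$. Its direct image under $f:D_1\to\Delta$ is
identified by $df$ with $K_C$, since $h^0(C,\mathcal O(y))=1$ for all $y$. By the Leray sequence, our class stays nonzero
in the first cohomology of the conormal bundle of $D_1$. This group injects into $\Coh^1(D_1,\Omega^1_P|_{D_1})$, because
all holomorphic $1$-forms on $D_1$ extend to $P$. Hence $a=0$.
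\end{proof}

We also use the existence of Shafarevich morphisms \cite[Theorem 1.3]{BBT}; see \cite{Ey}, \cite{DY} for earlier versions.
Let $\mathbb V$ be a semisimple complex local system on a connected normal variety. Then there is a morphism $\mathrm{sh}$
from it to a quasi-projective variety with the following property: for a morphism $f$ from a connected, possibly reducible
variety, $\mathrm{sh}\circ f$ is constant if and only if $f^*\mathbb V$ has finite monodromy.

\begin{proposition}\label{prop:finite}
Let $\rho:\pi\to\GL(V)$ be irreducible on each of four disjoint blocks. If the isomorphism class of $\rho$ has finite
orbit under the mapping class group, then the image of $\rho$ in $\PGL(V)$ is finite.
\end{proposition}

\begin{proof}
The stabilizer $\Gamma\subset\Mod(\Sigma,x)$ of the class of $\rho$ has finite index, and it contains the point-pushing
subgroup $\pi$. By Schur's lemma, the projectivization of $\rho$ extends to $\widetilde\rho:\Gamma\to\PGL(V)$. Again by
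Schur's lemma:
\begin{enumerate}
\item[$(*)$] if $\varphi\in\Gamma$ is the identity on a connected subsurface containing $x$ on which $\rho$ is irreducible,
then $\widetilde\rho(\varphi)=1$.
\end{enumerate}
Call a curve \emph{harmless} if it misses such a subsurface.

By Selberg's lemma, there is a subgroup $\Gamma'\subset\Gamma$ of finite index with torsion-free image. The quotient
$\mathcal Y$ of the augmented Teichm\"uller space of $(\Sigma,x)$ by $\Gamma'$ is a normal projective variety, finite over
$\overline M_{g,1}$ \cite{HK}. Let $\mathcal Y^\circ$ be the Zariski open subset where all pinched curves are harmless. The
stabilizer in $\Gamma'$ of a marked curve is virtually generated by powers of the twists along its pinched curves. By $(*)$,
the stabilizers over $\mathcal Y^\circ$ have finite, hence trivial, image. So $\widetilde\rho$ defines a semisimple local
system on $\mathcal Y^\circ$ with fiber $\End(V)$. Let $\mathrm{sh}$ be its Shafarevich morphism.

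Let $S_1,S_2$ be two of the four blocks, and let $C$ be very general of genus $g-g(S_1)-g(S_2)\geq2$. The variety $P$
parametrizes the stable $3$-pointed curves that stabilize to $C$. Attaching fixed general curves of genus $g(S_1)$ and
$g(S_2)$ at $y_1$ and $y_2$ gives a morphism $P\to\overline M_{g,1}$. Let $\widetilde P$ be the normalization of a component
of $P\times_{\overline M_{g,1}}\mathcal Y$ on which the two tails are marked by $S_1$ and $S_2$. It is finite over $P$.

Over $P\setminus D_3$, each node has at least one of the tails on the same side as $x$. So this part
$\widetilde P^\circ$ of $\widetilde P$ maps to $\mathcal Y^\circ$. Along $D_1$, the first tail and the rational component
carrying $x$ do not vary. The mapping classes arising from loops in $D_1$ are therefore virtually products of powers of the
twist along the harmless curve $\partial S_1$ and of classes as in $(*)$, and these commute. So the monodromy is finite on
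each component of the preimage of $D_1$. The same holds for $D_2$. Thus $\mathrm{sh}$ maps these preimages to a finite set.

Pull back a general hyperplane section of the target of $\mathrm{sh}$ to $\widetilde P^\circ$, push it forward to
$P\setminus D_3$, and take its closure. The result misses $D_1\cup D_2$. By Lemma \ref{lem:keel}, it has degree zero on the
curves $C\times\{y_1\}\times\{y_2\}$ with $y_1\neq y_2$. Hence $\mathrm{sh}$ contracts the components of their preimages.
This means that $\pi_1(\Sigma\setminus(S_1\cup S_2))$ has finite image in $\PGL(V)$.

Now cut $\Sigma$ along a separating curve with two of the four blocks on each side. By what we have just proved, both sides
have finite image in $\PGL(V)$. Pinch this curve, and let $x$ run over the resulting nodal curve. This gives a connected
complete curve in $\mathcal Y^\circ$. Each of its components is contracted by $\mathrm{sh}$, so the whole curve is contracted,
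and its monodromy group is finite. This group contains $\widetilde\rho(\pi\cap\Gamma')$.
\end{proof}

\section{Proofs of Theorems \ref{thm2} and \ref{thm1}}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $Y$ be a component through $\rho$ of the Zariski closure of the orbit of $\rho$ under $G^\circ\times\Mod(\Sigma,x)$. It is
stable under a subgroup of finite index, so it is twist invariant. If the conjugacy class of $\rho$ were open in $Y$, it would
have finite orbit. By Theorem \ref{thm3} and Proposition \ref{prop:finite}, the image of $\Ad\rho$ in $\PGL(\g)$ would then be
finite, which is false. So $Y=Y_\rho$ by Proposition \ref{prop:dich}. This proves (1).

Next we find a twist no positive power of which fixes the class of $\rho$. Choose a pencil for $\rho$ as in Lemma
\ref{lem:trace}, whose support misses a good block $B$. Not every class in $\Coh^1(\Sigma,\g)$ vanishes on the block $S$ of that
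lemma, since $\omega$ is nonzero on the homology of $S$. So for some loop $\alpha$ of the pencil, the function
$\sigma\mapsto\tr\Ad\sigma(\alpha)$ is nonconstant on $Y_\rho$. Elements of finite order in the finitely generated linear group
$\Ad\rho(\pi)$ have bounded order, and hence only finitely many traces. By (1), some $\sigma$ in the orbit of $\rho$ therefore has
the following two properties: $\Ad\sigma$ is irreducible on $B$, and $\Ad\sigma(\alpha)$ has infinite order. An element
conjugating $\sigma$ to $\sigma\circ\tau_\alpha^N$ centralizes the image of $\pi_1(\Sigma\setminus\alpha)$, so it acts on $\g$ by
a scalar. This forces $\Ad\sigma(\alpha)^N=1$, that is, $N=0$. A conjugate of $\tau_\alpha$ is thus the required twist.

Now let $\rho\in\mathcal R_Z$. By Corollary \ref{cor:Y} there is a twist invariant $Y$ with $\rho\in Y\subset\mathcal R_Z$. By the
previous paragraph, the conjugacy class of $\rho$ is not open in $Y$. So $Y=Y_\rho$ by Proposition \ref{prop:dich}, which proves (2).
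\end{proof}

To apply Theorem \ref{thm2}, we need one point of $Y_\rho$ at which the condition fails. It is supplied by the following
lemma, which is well known for connected groups.

\begin{lemma}\label{lem:unitary}
Let $g\geq8$. The variety $\Hom(\pi,\SL(r,\C))$ is irreducible. If $G$ is as in Theorem \ref{thm2} and $G\subset\Aut(\g)$, then
$Y_\rho$ contains a representation with relatively compact image.
\end{lemma}

\begin{proof}
Let $H$ be a simply connected simple group. All fibers of the map $H^4\to H$ given by $[a_1,b_1][a_2,b_2]$ are irreducible of
dimension $3\dim H$. Indeed, by Frobenius' formula a fiber over $\mathbb F_q$ has
$|H(\mathbb F_q)|^3\sum_\chi\chi(c)\chi(1)^{-3}$ points. The sum $\sum_{\chi\neq1}\chi(1)^{-2}$ tends to zero as $q\to\infty$
\cite[Theorem 1.1]{LS}. Every component has dimension at least $3\dim H$, so the Lang--Weil estimate gives the assertion. In
particular the map is flat, and its base change to any irreducible variety is irreducible. This proves the first statement.

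For the second, let $\mathfrak h$ be a simple ideal of $\g$, with stabilizer $\pi'\subset\pi$. Then $\rho$ is induced from a
representation $\rho':\pi'\to\Aut(\mathfrak h)$. Since $G$ contains $\Aut(\g)^\circ$, induction maps any irreducible family through
$\rho'$ into $Y_\rho$. So it suffices to deform $\rho'$. The group $O$ of diagram automorphisms of $\mathfrak h$ has order at most
$6$. By \cite[\S6]{DT}, a homomorphism from a surface group to a group of order less than the genus is trivial on some block of
genus one. Applying this twice, choose standard generators of $\pi'$ such that $a_1,b_1,a_2,b_2$ map trivially to $O$.

Let $H$ be the simply connected group of $\mathfrak h$, and lift the images of all the generators to $H\rtimes O$. Then
$\prod[a_i,b_i]$ is a central element $z$ of $H$. By the first paragraph, the solutions of $\prod[a_i,b_i]=z$ in the same cosets of
$H$ form an irreducible variety. It contains a solution in $K\rtimes O$, where $K$ is an $O$-stable maximal compact subgroup of $H$,
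because every element of $K$ is a commutator \cite{Got}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We may assume $r\geq2$. Choose $c$ so small that $g\geq8$ and Theorem \ref{thm2} applies to all groups of dimension at most $r^2$.
The exceptional sets are closed analytic subsets of $\Par$, so it suffices to show that they are proper.

For (2), tensor with a flat line bundle, so that $G=\SL(r,\C)$. There is a very stable bundle on $X$ with trivial determinant
\cite{La}, and it has a connection with monodromy in $\mathrm{SU}(r)$ \cite{NS}. This monodromy lies in $Y_\rho$ by Lemma
\ref{lem:unitary}. By Theorem \ref{thm2}(2), some $E_t$ is very stable.

For (1), an extension of semistable bundles of degree zero is semistable, so we may assume that $\rho$ is irreducible. The Zariski
closure $G$ of its image is then reductive. Decompose $[\g,\g]$ into irreducible $G$-modules $\g_i$. Theorem \ref{thm2} and Lemma
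\ref{lem:unitary} apply to the representation of $\pi$ on each $\g_i$. Unitary flat bundles are semistable, so the flat bundle with
fiber $\g_i$ is semistable on $X_t$ for general $t$.

Pass to the finite \'etale cover of $X_t$ on which the monodromy lies in $G^\circ$. The adjoint bundle of the flat $G^\circ$-bundle
there is the sum of a trivial bundle and the pullbacks of the bundles just considered. So this principal bundle is semistable. By
\cite[Theorem 3.18]{RR}, the vector bundles associated to it by irreducible representations of $G^\circ$ are semistable. They are flat,
hence of degree zero, and the pullback of $E_t$ is a sum of such bundles. Therefore $E_t$ is semistable.
\end{proof}

We have not tried to optimize the exponent $25$, and we have not treated connections with poles. Apart from the condition $g\geq8$, the
bound on the genus enters only through Theorem \ref{thm3}. A proof of that theorem for $g\geq C\log r$ would thus give Theorem
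\ref{thm1} for $r\leq e^{cg}$, which by the examples of \cite{LL} would be optimal up to the value of $c$.

\end{document}
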